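# Matrix Completion at the Degrees-of-Freedom Limit in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n_1\times n_2$ matrix of rank $r$ has $d=r(n_1+n_2-r)$ degrees of freedom, so it cannot be recovered from fewer than $d$ entries. Experiments have long suggested that barely more than $d$ random entries suffice for efficient recovery, whereas the available guarantees ask for an unspecified multiple of $d\log n$. We close this gap for the standard random instance, a product of two Gaussian factors, at all ranks from $\mathrm{polylog}(n)$ to $n/\mathrm{polylog}(n)$. For every fixed $\epsilon>0$, we show that $(1+\epsilon)d$ random entries suffice to compute, in polynomial time, a point from which projected gradient descent converges linearly to the true matrix. With $(1-\epsilon)d$ entries every method fails. The key step is a way to reuse the same observations for logarithmically many rounds of least squares while keeping the independence that fresh observations would provide.

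## I. Introduction

Low-rank matrix completion is the constrained least squares problem

$$\min_{Z\in\mathbb R^{n_1\times n_2}}\ \tfrac12\|\mathcal P_\Omega(Z-M)\|_F^2\quad\text{s.t. }\operatorname{rank}(Z)\le r, \tag{1}$$

where $M$ has rank $r$ and $\mathcal P_\Omega$ keeps only the entries in the observed set $\Omega$. Write $n=\max(n_1,n_2)$ and $d=r(n_1+n_2-r)$.

Projected gradient descent (PGD) is a basic method for (1) [2]. Vu and Raich [1] determined its asymptotic rate and an explicit region of convergence. Their only requirement on $\Omega$ is that $\mathcal P_\Omega$ be injective on the $d$-dimensional tangent space at $M$, which is possible with as few as $d$ entries. Their result is local. It leaves open whether so few random entries meet the requirement, and whether the region of convergence can then be reached efficiently.

Global guarantees need many more entries. The line of work in [3]–[5] has recently reached $O(\mu rn\log n)$ entries for $\mu$-incoherent matrices [6], [7]; see [8] for nonconvex methods. That order is optimal in the worst case [9], but it does not describe the usual test instance, in which $M$ is a product of Gaussian factors. There, iterative methods are observed to succeed with little more than $d$ entries [10], [11], in line with non-rigorous predictions from statistical physics [12]. Similar behavior has been reported for dense Gaussian measurements [13]. Rigidity theory addresses identifiability [14], and the counting bound is asymptotically sharp for the related rigidity problem on random graphs in a range of dimensions [15]. These results supply no recovery algorithm.

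**Our Contribution.** We prove that $d$ is the sharp threshold for polynomial-time exact completion of the Gaussian product, over a wide range of ranks. To our knowledge, this is the first guarantee for efficient completion from random entries that attains the counting bound with constant one.

The constant has a simple origin. Regressing a row with $D$ observed entries on $r$ approximate features multiplies the squared error by about $r/(D-r)$. At sampling rate $p$, a row step followed by a column step therefore contracts when

$$\frac{r}{pn_2-r}\cdot\frac{r}{pn_1-r}<1,\qquad\text{that is,}\qquad pn_1n_2>r(n_1+n_2).$$

This calculation assumes that the features are independent of the row being fitted. Drawing fresh samples in each round, as in [16], would multiply the sample size by the number of rounds. Instead, we cut the rows and columns into $O(\log n)$ blocks, and fit each block with features computed recursively without that block. The recursion depends only on the *set* of deleted blocks, so it has polynomially many states.

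Several ingredients have precedents. Excluding a row from its own features is the cavity idea behind message-passing versions of alternating least squares [17]. Dynamic programming over subsets of $O(\log n)$ classes is color coding [18], which Hopkins and Steurer [19] used to evaluate self-avoiding-walk estimators. Our regression calculation is a leave-one-out argument in the style of [20]. What is new is a nonlinear recursion that combines these ideas, together with an invariant that keeps the sharp factor $r/(D-r)$ for all $O(\log n)$ rounds.

**Organization.** Section II gives the model and background. Section III states the main theorem, describes the algorithm, and proves the theorem from four lemmas. Section IV lists open problems. The lemmas are proved in the appendices.

## II. Preliminaries

### A. The Random Model

Fix $\epsilon\in(0,1)$ and put $\ell=\log n$. We assume

$$\min(n_1,n_2)\ge\epsilon n,\qquad \ell^{C_0}\le r\le n/\ell^{C_0}, \tag{2}$$

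where $C_0$ is a large absolute constant. The unknown matrix is $M=UV^\top$, where $U\in\mathbb R^{n_1\times r}$ and $V\in\mathbb R^{n_2\times r}$ have independent $\mathcal N(0,1)$ entries. Each position belongs to $\Omega$ independently with probability $p$. The algorithm knows $r$, $p$ and $\epsilon$. Running time counts real arithmetic operations and singular value decompositions.

### B. Notations

The rows of a matrix $X$ are $x_j^\top$, and $X_S$ consists of the rows indexed by $S$. We write $\Pi_X$ for the projector onto the column space of $X$, $X^+$ for the pseudoinverse, and $\|\cdot\|$ for the Euclidean or spectral norm. An average over an index set $G$ is written $\langle\cdot\rangle_G$; for example, $\langle xx^\top\rangle_G=X_G^\top X_G/|G|$.

Throughout, $n$ is large. Constants $c,C>0$ depend only on $\epsilon$, and asymptotic notation is uniform in all other parameters. For matrices it refers to the spectral norm. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $n^{-\omega(1)}$.

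We write $a\prec b$, or $a=O_\prec(b)$, if $\|a\|\le\ell^{k}b$ for an absolute exponent $k$ that does not depend on $C_0$ or on the round of the algorithm. Set

$$\delta=\min(r,n/r)^{-1/10}.$$

Only finitely many exponents $k$ occur below. We choose $C_0$ so large that every $O_\prec(\delta)$ term is $o(1)$.

### C. Projected Gradient Descent

Let $\mathcal P_r$ be a best rank-$r$ approximation. PGD with unit step size is

$$M^{(k+1)}=\mathcal P_r\big(M^{(k)}-\mathcal P_\Omega(M^{(k)}-M)\big). \tag{3}$$

Let $\mathcal T=\{AV^\top+UB^\top\}$ be the tangent space at $M$, and define

$$\lambda(\Omega)=\min\{\|\mathcal P_\Omega Z\|_F^2: Z\in\mathcal T,\ \|Z\|_F=1\}.$$

**Proposition 1** ([1, Lemma 2 and Sec. IV-D]). *If $\operatorname{rank}M^{(0)}\le r$, the errors $\varepsilon_k=\|M^{(k)}-M\|_F$ satisfy*

$$\varepsilon_{k+1}\le(1-\lambda(\Omega))\,\varepsilon_k+\frac{8(1+\sqrt2)}{\sigma_r(M)}\,\varepsilon_k^2 .$$

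### D. Random Matrix Estimates

Besides classical scalar inequalities (Hanson–Wright, Freedman, Anderson, symmetrization and contraction), we use three matrix estimates.

**(T1)** [21] If $Z$ has $k$ i.i.d. rows of dimension at most $2r$ and sub-Gaussian norm at most $L$, then with probability at least $1-2e^{-u}$,
$$\|Z^\top Z-\mathbb EZ^\top Z\|\le CL^2\big(\sqrt{k(r+u)}+r+u\big).$$
With the same probability, the singular values of a standard Gaussian $k\times r$ matrix lie within $\sqrt r+\sqrt{2u}$ of $\sqrt k$.

**(T2)** [22] Let $Z_i$ be independent centered matrices of dimensions at most $n$ with $\|Z_i\|\le L$. Suppose $\sum\mathbb EZ_iZ_i^\top$ and $\sum\mathbb EZ_i^\top Z_i$ have norm at most $v$. Then w.o.p. $\|\sum Z_i\|\le\ell\sqrt v+\ell^2L$.

**(T3)** [23, Sec. 4] Let $Z$ have dimensions at most $n$ and independent centered entries bounded by $L$. Let $s_1^2$ and $s_2^2$ be the largest row sum and column sum of the entry variances. For every integer $k\ge1$,
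$$(\mathbb E\|Z\|^{2k})^{1/2k}\le n^{1/k}(s_1+s_2+C\sqrt k\,L).$$

## III. Global Convergence Analysis

### A. Main Result

**Theorem 1.** *Consider the model of Section II-A.*

1. *If $pn_1n_2\ge(1+\epsilon)d$, then Algorithm 1 below computes a matrix $M^{(0)}$ in time $n^{O(1/\epsilon^2)}$. With probability at least $1-C/n$, the PGD iterates (3) satisfy*
$$\|M^{(k)}-M\|_F\le n^{-4}\Big(1-\frac1{2n^3}\Big)^k\quad\text{for all }k\ge0 .$$
2. *If $pn_1n_2\le(1-\epsilon)d$, then no estimator recovers $M$ with probability greater than $e^{-cd}$.*

Thus, above the threshold, accuracy $\xi$ is reached in time polynomial in $n$ and $\log(1/\xi)$.

**Remark 1.** Some lower bound on $r$ is necessary. If $r=o(\log n)$, a sample of $O(d)$ entries typically misses entire rows. The exponent of the running time grows as $\epsilon\to0$, so the theorem locates the threshold of tractability but does not give a practical solver.

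### B. The Initialization

*Error schedule.* Let $\tau_1$ be a constant depending only on $\epsilon$, fixed in Appendix B. For $t\ge2$, put

$$\tau_t=\frac{\tau_{t-1}}{1+\epsilon/4}\times\begin{cases}n_1/n_2,&t\text{ odd},\\ n_2/n_1,&t\text{ even}.\end{cases}$$

Let $T$ be the least odd integer with $\tau_T\le n^{-12}$. Then $T=O(\ell/\epsilon)$, and $n^{-13}\le\tau_t\le C$ for $t\le T$.

*Samples.* Put $q=(1+\epsilon/2)\,r(n_1+n_2)/(n_1n_2)$ and $q'=q/\ell^2$. Since $q+Tq'\le p$, we can generate independent Bernoulli samples $\Omega_0,\Omega_1,\dots,\Omega_T\subset\Omega$ with rates $q,q',\dots,q'$. To do so, thin $\Omega$ to the rate of their union, and draw the memberships of each remaining position from their conditional law. The main sample $\Omega_0$ is used in every round.

*Windows.* Partition the rows into $K=\lceil20T/\epsilon\rceil$ blocks of nearly equal size, and do the same for the columns. Every block $G$ satisfies $r/|G|\prec\delta^{10}$. For $0\le t\le T$, a *window of level $t$* is a pair $(\mathcal I,\mathcal J)$ of row and column sets obtained by deleting $T-t$ blocks in total.

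Every window has $|\mathcal I|\ge(1-\epsilon/10)n_1$ and $|\mathcal J|\ge(1-\epsilon/10)n_2$. With $D=q|\mathcal J|$, it follows that

$$0<\frac r{D-r}\le\frac{n_1/n_2}{1+\epsilon/3},\qquad q|\mathcal I||\mathcal J|\ge(1+\epsilon/3)\,r\,(|\mathcal I|+|\mathcal J|). \tag{4}$$

For each window of level $t$, the algorithm stores a matrix $X_t(\mathcal I,\mathcal J)$ with $r$ columns. Its column space estimates that of $V_{\mathcal J}$ when $t$ is even, and that of $U_{\mathcal I}$ when $t$ is odd.

---

**Algorithm 1** (Least squares with deleted blocks)

*Level 0.* For each window of level 0, restrict $\mathcal P_{\Omega_0}M$ to the window and take its top $r$ right singular vectors. Multiply them by $\sqrt{|\mathcal J|}$, and set to zero every row whose squared norm exceeds $r\ell$. Store the result as $X_0(\mathcal I,\mathcal J)$.

*Levels $t=1,\dots,T$.* For odd $t$, process each window of level $t$ as follows. For even $t$, exchange the roles of rows and columns.

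1. *Regression.* For each row block $G\subset\mathcal I$, take $X=X_{t-1}(\mathcal I\setminus G,\mathcal J)$. For $i\in G$, let $S_i=\{j\in\mathcal J:(i,j)\in\Omega_0\}$ and compute
$$\hat u_i=R_i\sum_{j\in S_i}M_{ij}x_j,\qquad R_i=\begin{cases}D^{-1}I,&t=1,\\ (X_{S_i}^\top X_{S_i}+\Gamma)^{-1},&t\ge2,\end{cases}$$
where $\Gamma=(r\tau_{t-1}/\ell)\langle xx^\top\rangle_{\mathcal J}$. Put $\hat M_G=\hat U_GX^\top$ if $t\ge2$, and $\hat M_G=0$ if $t=1$.
2. *Gradient step.* Stack the blocks into $\hat M$. On the window, form $\tilde M=\hat M+\mathcal P_{\Omega_t}(M-\hat M)/q'$.
3. *Alignment.* Let $W$ be the matrix $X$ used for the first block of $\mathcal I$. Block $G$ of $X_t(\mathcal I,\mathcal J)$ is $\Pi_{\hat U_G}\tilde M_GW$.

*Output.* Return $M^{(0)}=\mathcal P_r(\hat M)$, with $\hat M$ from level $T$. If a required inverse does not exist, return $0$.

---

Different blocks use different features, and hence different coordinates in $\mathbb R^r$. The last two steps put all blocks in common coordinates. There are at most $4^K=n^{O(1/\epsilon^2)}$ windows, which gives the running time.

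Two properties follow directly from the construction.

- *Independence.* The matrix $X_{t-1}(\mathcal I\setminus G,\mathcal J)$ uses only entries inside its window. Hence $(u_i,S_i)_{i\in G}$ is independent of the pair formed by this matrix and $V$. Also, $\Omega_t$ is independent of everything computed before the gradient steps of level $t$.
- *Invariance.* Multiplying a stored matrix on the right by an invertible matrix changes neither $\hat M$ nor any later column space. We may therefore normalize stored matrices freely in the analysis.

### C. Proof of Theorem 1

We show that level 0 is correlated with the truth, that each regression contracts the error, and that the alignment preserves this gain. We then check that the output lies in the region of convergence of PGD. The lemmas on levels $t\ge1$ are stated for row steps; column steps follow by transposition.

Call $V$ *typical* if the following three properties hold:

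- $\|v_j\|^2=(1+o(1))r$ for every $j$.
- $\langle vv^\top\rangle_G=I+o(1)$ on every column block $G$.
- For every window, a Bernoulli($q$) subset $S\subset\mathcal J$ gives a matrix $V_S$ with all $r$ singular values in $[c\sqrt r,C\sqrt r]$, w.o.p. conditionally on $V$.

By (T1), (4) and Markov's inequality, $V$ is typical w.o.p. The same holds for $U$.

**Step 1:** The spectral start is correlated with every direction of $V$.

**Lemma 1.** *For each window of level 0, w.o.p. $\sigma_r\big(X_0(\mathcal I,\mathcal J)^\top V_{\mathcal J}\big)\ge cn$.*

The proof is in Appendix A. We normalize $X_0$ so that $X_0^\top V_{\mathcal J}=|\mathcal J|I$. Then $\|X_0\|\le C\sqrt n$, and its rows have squared norm at most $Cr\ell$.

**Step 2:** The following invariant passes from one level to the next. It is imposed block by block, so no independence between blocks is needed.

**Definition 1.** A matrix $X\in\mathbb R^{\mathcal J\times r}$ is *$\tau$-accurate* for $V$ if it can be normalized, by an invertible right factor, so that the vectors $e_j=v_j-x_j$ and $z_j=(x_j,e_j/\sqrt\tau)\in\mathbb R^{2r}$ satisfy the following on every block $G\subset\mathcal J$:

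- **(A1)** $\langle ee^\top\rangle_G\preceq\frac\tau{1+\tau}I$ and $\|\langle xe^\top\rangle_G\|\le\delta\sqrt\tau$.
- **(A2)** $\|z_j\|^2\le r\ell$ for all $j$, and $\|\sum_{j\in F}z_jz_j^\top\|\le\delta|G|$ for all $F\subset G$ with $|F|\le\delta^2|G|$.
- **(A3)** $\big\langle\,|z^\top Qz-\langle z^\top Qz\rangle_G|\,\big\rangle_G\le\delta^4r\|Q\|$ for every $Q\in\mathbb R^{2r\times2r}$.

**Definition 2.** Let $S\subset\mathcal J$ be Bernoulli($q$). A matrix-valued function $\Phi(S)$ is *tame* if $\|\Phi(S)\|\le n^C$ always, $\Phi(S)\prec1$ w.o.p., and $\operatorname{rank}(\Phi(S)-\Phi(S'))\le|S\triangle S'|$ for all $S,S'$.

**Lemma 2.** *Fix a typical $V$ and the features $X$ of a regression at level $t$. Assume that $X$ satisfies the conclusion of Lemma 1 if $t=1$, and is $\tau_{t-1}$-accurate if $t\ge2$. With $X$ normalized, $\hat u_i=(I+B(S_i))u_i$, where $B/\sqrt{\tau_t}$ is tame and*

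$$\mathbb EB=o(\sqrt{\tau_t}),\qquad \mathbb EBB^\top\preceq(1-c)\,\tau_tI. \tag{5}$$

The proof is in Appendix B.

**Step 3:** The alignment restores the invariant at the new error level.

**Lemma 3.** *Fix a window of level $t$. Outside an event of probability $n^{-\omega(1)}$, the following holds. If the hypotheses of Lemma 2 are met for every block $G\subset\mathcal I$, then $X_t(\mathcal I,\mathcal J)$ is $\tau_t$-accurate for $U$, and $\max_{i,j}|\hat M_{ij}-M_{ij}|\prec\sqrt{\tau_tr}$ on the window.*

The proof is in Appendix C. There are polynomially many windows, so a union bound and induction on $t$ show that w.o.p. these conclusions hold at every level. At level $T$ we obtain

$$\|M^{(0)}-M\|_F\le2\|\hat M-M\|_F\prec n\sqrt{\tau_Tr}\le n^{-9/2},$$

and hence $\varepsilon_0\le n^{-4}$.

**Step 4:** It remains to bound the region of convergence from below.

**Lemma 4.** *With probability at least $1-C/n$, we have $\lambda(\Omega_0)\ge n^{-3}$.*

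The proof is in Appendix D. Now $\lambda(\Omega)\ge\lambda(\Omega_0)$, and w.o.p. $\sigma_r(M)\ge cn$. Whenever $\varepsilon_k\le n^{-4}$, Proposition 1 gives $\varepsilon_{k+1}\le(1-n^{-3}+Cn^{-5})\varepsilon_k$. Part 1 follows by induction.

**Step 5:** For part 2, Chernoff's bound gives $|\Omega|<d$ with probability at least $1-e^{-cd}$. Fix such an $\Omega$ and any randomness used by the estimator. On the $d$-dimensional manifold of rank-$r$ matrices, the analytic map $\mathcal P_\Omega$ has locally constant rank less than $d$ outside a null set. In local coordinates it is therefore a projection with fibers of positive dimension. The set on which the estimator is correct meets each fiber at most once, so it is null by Fubini's theorem. The law of $M$ is absolutely continuous on the manifold, because $(U,V)\mapsto UV^\top$ is a submersion at full-rank pairs. This proves Theorem 1. ∎

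## IV. Conclusion and Future Work

For products of Gaussian factors in the range (2), the region of convergence of PGD can be reached in polynomial time as soon as the number of observations exceeds the degrees of freedom by any fixed proportion. Exact completion in this model therefore has no computational gap at leading order.

Three questions remain open. First, the nonzero singular values in this model are nearly equal. For ill-conditioned matrices, weak directions are invisible to the spectral start and would have to be found later. Second, ranks proportional to $n$ are not covered, since our blocks must contain many more than $r$ rows. Third, we do not know whether the threshold can be reached with a running-time exponent independent of $\epsilon$, or by PGD started from zero.

## Appendix A: Proof of Lemma 1

Write $a=|\mathcal I|$ and $b=|\mathcal J|$. Let $U$, $V$, $M$ and $Y=\mathcal P_{\Omega_0}M$ denote restrictions to the window, and let $\hat V$ hold the top $r$ right singular vectors of $Y$. Note that $a,b\asymp n$ and $q\asymp r/n$.

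W.o.p. all entries of $M$ are $O_\prec(\sqrt r)$, its rows have squared norm $(1+o(1))rb$, and its columns have squared norm $(1+o(1))ra$. Condition on $M$ and apply (T3) to $Y-qM$ with $k=\lceil\ell^3\rceil$. The inequalities of Markov and Weyl give, w.o.p.,

$$\sigma_{r+1}(Y)^2\le(1+o(1))qr(\sqrt a+\sqrt b)^2\le(2+o(1))qr(a+b),\qquad\|Y\|\le Cr. \tag{6}$$

For a unit vector $w$ in the column space of $V$, put $m_1=\|Yw\|^2$ and $m_2=\|Y^\top Yw\|^2$. Expanding $w$ in right singular vectors of $Y$ shows that

$$m_2-\sigma_{r+1}(Y)^2m_1\le\|Y\|^4\,\|\hat V^\top w\|^2. \tag{7}$$

We bound the left side from below.

Let $P_i$ be the coordinate projector onto the columns observed in row $i$, and let $g_i=V^\top P_iw$. W.o.p. the pair $(V,\Omega_0)$ satisfies

$$\|P_iV\|^2\le Cr,\qquad\|P_iV\|_F^2=(1+o(1))qrb,\qquad\textstyle\sum_iP_i\preceq CrI,$$

and, simultaneously for all $w$,

$$\|g_i\|^2\le Cr^2/n,\qquad\textstyle\sum_i\|g_i\|^2=(1+o(1))(q^2ab+qra).$$

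The last estimate is (T2) for the matrices $(V^\top P_iV)^2$, truncated at norm $Cr^2$. Given $V$, they are independent with mean $q^2(V^\top V)^2+q(1-q)\sum_j\|v_j\|^2v_jv_j^\top$.

Condition on such a pair, and fix $w$ and a small constant $\kappa>0$. The coordinates $\xi_i=u_i^\top g_i$ of $Yw$ are independent Gaussians. For a large constant $L$, Bernstein's inequality shows that with probability $1-e^{-cn}$,

$$m_1\ge(1-\kappa)(q^2ab+qra),\qquad\sum_{i\in\mathcal I'}\xi_i^2\ge(1-\kappa)m_1,$$

where $\mathcal I'=\{i:\xi_i^2\le Lr^2/n\}$.

Now condition also on all $\xi_i$, and on $u_i$ for $i\notin\mathcal I'$. The vector $Y^\top Yw=\sum_i\xi_iP_iVu_i$ is Gaussian with covariance

$$\sum_{i\in\mathcal I'}\xi_i^2\,P_iV(I-\Pi_{g_i})V^\top P_i .$$

This covariance has trace at least $(1-2\kappa)qrb\,m_1\ge cr^4$ and norm at most $Cr^4/n$. Project the vector onto $w^\perp$. By Anderson's inequality, removing its mean can only increase the probability of a centered ball. Gaussian concentration then shows that the projection has squared norm at least $(1-3\kappa)qrb\,m_1$, with probability $1-e^{-cn}$. The component along $w$ equals $m_1$, so by (4),

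$$\frac{m_2}{m_1}\ge m_1+(1-3\kappa)qrb\ge(1-3\kappa)(2+\epsilon/3)\,qr(a+b).$$

For small $\kappa$, (6) and (7) now give $\|\hat V^\top w\|\ge2c_1$ for a constant $c_1>0$. A union bound over a $c_1$-net of size $e^{O(r)}$ yields $\sigma_r(\hat V^\top V)\ge c\sqrt n$ w.o.p.

Finally, the algorithm sets at most $b/\ell$ rows to zero. By (T1) and a union bound, w.o.p. $\|V_F\|=o(\sqrt n)$ for every set $F$ of that size. This step therefore changes $X_0^\top V$ by $o(n)$. ∎

## Appendix B: Proof of Lemma 2

We first record why tameness is useful.

**Lemma 5.** *If $\Phi$ is tame and $Q$ is fixed with $\|Q\|\le C$, then $\operatorname{tr}(Q\Phi)$ and $\operatorname{tr}(\Phi^\top Q\Phi)$, whenever defined, are w.o.p. within $O_\prec(\sqrt r)$ of their means.*

*Proof.* Restrict either function to the sets $S$ for which $\Phi(S)\prec1$. By the rank condition, it is Lipschitz there for the Hamming distance, with a constant $L\prec1$. Extend it to an $L$-Lipschitz function of all $S$. Its Doob martingale has increments at most $L$ and total conditional variance at most $DL^2$, so Freedman's inequality applies. The polynomial bound on $\Phi$ shows that the extension changes the mean by $n^{-\omega(1)}$. ∎

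*The case $t=1$.* Here $B=X_S^\top V_S/D-I$, which is tame by (T2). It has mean zero, and

$$\mathbb EBB^\top=\frac{q(1-q)}{D^2}\sum_j\|v_j\|^2x_jx_j^\top\preceq C_1I.$$

The constant $C_1$ comes from Lemma 1 and depends only on $\epsilon$. We set $\tau_1=2C_1$.

For the rest of the proof, let $t\ge2$, $\tau=\tau_{t-1}$ and $s=\tau/(1+\tau)$. The letter $G$ now ranges over the column blocks of $\mathcal J$. By (A1) and typicality,

$$(1-s-o(1))I\preceq\Sigma_G:=\langle xx^\top\rangle_G\preceq(1+o(1))I. \tag{8}$$

Put $E=V_{\mathcal J}-X$ and $R=(X_S^\top X_S+\Gamma)^{-1}$. Then

$$B=RX_S^\top V_S-I=R(X_S^\top E_S-\Gamma).$$

*Tameness.* By (A2) and (T2), w.o.p. $\|X_S\|^2\le2r\ell^3$ and $\|E_S\|^2\le2\tau r\ell^3$. If $\tau\ge\ell^{-4}$, then $\|R\|\le\|\Gamma^{-1}\|\prec1/r$. Otherwise $\|E_S\|=o(\sqrt r)$, and typicality gives $\|R\|\le C/r$. In both cases, w.o.p. $R\prec1/r$ and $B\prec\sqrt\tau$. Because $\tau\ge n^{-13}$, both matrices are always polynomially bounded. Events of probability $n^{-\omega(1)}$ are thus negligible in all expectations below.

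Define $h_j=x_j^\top Rx_j$ and $f_j=e_j-B^\top x_j$. By the Sherman–Morrison formula, inserting an index $j\notin S$ makes the replacements

$$R\to R-\frac{Rx_jx_j^\top R}{1+h_j},\qquad B\to B+\frac{Rx_jf_j^\top}{1+h_j},\qquad f_j\to\frac{f_j}{1+h_j}. \tag{9}$$

Hence $rR$ and $B/\sqrt\tau$ are tame.

*Exact identities.* Let $\bar q=q/(1-q)$. For every function $\varphi$,

$$\mathbb E\sum_{j\in S}\varphi(j,S)=\bar q\,\mathbb E\sum_{j\notin S}\varphi(j,S\cup\{j\}). \tag{10}$$

We apply (9) and (10) to the relations

$$|S|-r\le\sum_{j\in S}(1-h_j),\qquad I=\Gamma R+\sum_{j\in S}x_jx_j^\top R,\qquad\Gamma(I+B)=\sum_{j\in S}x_jf_j^\top,$$

and to the last one multiplied on the right by $B^\top$. With $\Psi=\mathbb EBB^\top$, this gives

$$\begin{aligned}
D-r&\le\bar q\,\mathbb E\sum_{j\notin S}\frac1{1+h_j},\\
I-\Gamma\,\mathbb ER&=\bar q\,\mathbb E\sum_{j\notin S}\frac{x_jx_j^\top}{1+h_j}R,\\
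\Gamma(I+\mathbb EB)&=\bar q\,\mathbb E\sum_{j\notin S}\frac{x_jf_j^\top}{1+h_j},\\
\Gamma(\mathbb EB^\top+\Psi)&=\bar q\,\mathbb E\sum_{j\notin S}\Big[\frac{x_jf_j^\top}{1+h_j}B^\top+\frac{\|f_j\|^2x_jx_j^\top}{(1+h_j)^2}R\Big].
\end{aligned} \tag{11}$$

*Replacing the weights by block constants.* Let $a_G=\mathbb E\langle h\rangle_G=\operatorname{tr}(\Sigma_G\mathbb ER)$ and $b_G=\mathbb E\langle\|f\|^2\rangle_G$. By Lemma 5, w.o.p. these two block averages lie within $O_\prec(\delta^5)$ and $O_\prec(\delta^5\tau r)$ of their means.

The quantities $h_j$ and $\|f_j\|^2$ are quadratic forms in $z_j$, with matrices of norm $O_\prec(1/r)$ and $O_\prec(\tau)$. Condition (A3) applies to these matrices even though they depend on $S$. By Markov's inequality, w.o.p.

$$h_j=a_G+O_\prec(\delta),\qquad\|f_j\|^2=b_G+O_\prec(\delta\tau r)$$

for all but $2\delta^3|G|$ indices in $G$. These exceptions, together with $S\cap G$, number at most $\delta^2|G|$. Their contribution is controlled by (A2), which also gives $\|f_j\|^2\prec\tau r$ for every $j$.

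Define the deterministic matrices

$$H=\sum_G\frac{\bar q|G|}{1+a_G}\Sigma_G,\qquad N=\sum_G\frac{\bar q|G|\,b_G}{(1+a_G)^2}\Sigma_G,\qquad A=H+\Gamma.$$

Using the second part of (A1) for the middle estimate, we obtain w.o.p.

$$\begin{aligned}
\bar q\sum_{j\notin S}\frac{x_jx_j^\top}{1+h_j}&=H+O_\prec(\delta r),\\
\bar q\sum_{j\notin S}\frac{x_jf_j^\top}{1+h_j}&=-HB+O_\prec(\delta r\sqrt\tau),\\
\bar q\sum_{j\notin S}\frac{\|f_j\|^2x_jx_j^\top}{(1+h_j)^2}&=N+O_\prec(\delta\tau r^2).
\end{aligned}$$

*Solving the identities.* The first line of (11) gives $\sum_G\bar q|G|/(1+a_G)\ge D-r-o(r)$. By (8),

$$(1-o(1))(1-s)(D-r)I\preceq H\preceq A\preceq CrI. \tag{12}$$

Since $\|\Gamma\|\le2r\tau/\ell$ and $N\prec\tau r^2$, the other three lines give, in order,

$$\mathbb ER=A^{-1}+O_\prec(\delta/r),$$
$$\mathbb EB=-A^{-1}\Gamma+O_\prec(\delta\sqrt\tau)=o(\sqrt\tau),$$
$$\Psi=A^{-1}NA^{-1}+o(\tau). \tag{13}$$

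In particular, $a_*:=\max_Ga_G\le C$.

Let $\mu$ be the least number such that $\Psi\preceq\mu A^{-1}$. Then $\mu\prec\tau r$, and (A1) yields

$$b_G\le sr+\operatorname{tr}(\Sigma_G\Psi)+o(\tau r)\le sr+\mu a_G+o(\tau r).$$

Suppose $\mu\ge sr$. Then

$$\frac{b_G}{1+a_G}\le\mu':=\mu-\frac{\mu-sr}{1+a_*}+o(\tau r),$$

so $N\preceq\mu'H\preceq\mu'A$. By (12) and (13), $\mu\le\mu'+o(\tau r)$. Thus in every case $\mu\le sr+o(\tau r)$. Using (12) once more,

$$\Psi\preceq(1+o(1))\frac{s}{1-s}\cdot\frac r{D-r}\,I=(1+o(1))\,\tau\,\frac r{D-r}\,I.$$

By (4) and the definition of $\tau_t$, this proves (5). ∎

## Appendix C: Proof of Lemma 3

Write $\tau=\tau_t$.

*One block.* Fix a row block $G$. Condition on $V$ and on the features used for $G$, and assume that they meet the hypotheses of Lemma 2. The vectors

$$y_i=\big(u_i,\ B(S_i)u_i/\sqrt\tau\big)=\Phi(S_i)u_i,\qquad i\in G,$$

are i.i.d., and $\Phi$ is tame. For fixed $Q$ with $\|Q\|\le1$, the Hanson–Wright inequality in $u_i$ and Lemma 5 give

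$$y_i^\top Qy_i=\mathbb Ey^\top Qy+O_\prec(\sqrt r)\quad\text{w.o.p.} \tag{14}$$

In particular, (5) implies $\|y_i\|^2\le3r$ w.o.p.

Set $y_i=0$ if this bound or the bound $\Phi(S_i)\prec1$ fails. W.o.p. this changes nothing, and it changes the moments used here by $n^{-\omega(1)}$. The $y_i$ now have sub-Gaussian norm $O_\prec(1)$. Apply (T1) with $u=r$, and then with $u=2\ell\delta^2|G|$ and a union bound over subsets. We obtain, w.o.p.,

$$\langle yy^\top\rangle_G=\mathbb Eyy^\top+O_\prec(\delta^5),\qquad\max_{|F|\le\delta^2|G|}\Big\|\sum_{i\in F}y_iy_i^\top\Big\|\prec\delta^2|G|. \tag{15}$$

Next let $\phi_Q(y)=|y^\top Qy-\mathbb Ey^\top Qy|/r$, which is at most $6$. By (14), $\mathbb E\phi_Q\prec r^{-1/2}$. With independent random signs $\zeta_i$, symmetrization and contraction give

$$\mathbb E\sup_{\|Q\|\le1}\big(\langle\phi_Q\rangle_G-\mathbb E\phi_Q\big)\le\frac Cr\,\mathbb E\big\|\langle\zeta\,(yy^\top-\mathbb Eyy^\top)\rangle_G\big\|_*\le C\sqrt{r/|G|}.$$

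The last step bounds the nuclear norm by $\sqrt{2r}$ times the Frobenius norm. By the bounded differences inequality, w.o.p.

$$\sup_{\|Q\|\le1}\big\langle\,|y^\top Qy-\langle y^\top Qy\rangle_G|\,\big\rangle_G\prec\delta^5r. \tag{16}$$

The bound $\|y_i\|^2\le3r$, together with (15) and (16), shows that **the vectors $Ly_i$ satisfy (A2) and (A3) for every matrix $L$ with $\|L\|\le C$**, even if $L$ depends on all the data.

For $t\ge2$, we have $M_{ij}-\hat M_{ij}=u_i^\top(e_j-B(S_i)^\top x_j)$. The vector in parentheses is independent of $u_i$ and w.o.p. has norm $O_\prec(\sqrt{\tau r})$. This gives the entrywise bound in the lemma. For $t=1$, that bound is just $M_{ij}\prec\sqrt r$.

By a union bound, all these conclusions hold for all blocks at once.

*Projection within a block.* Write $\hat U_G=U_G+\Delta$ and $\Pi=\Pi_{\hat U_G}$. By (5) and (15),

$$\frac{U_G^\top U_G}{|G|}=I+o(1),\qquad\frac{\Delta^\top U_G}{|G|}=o(\sqrt\tau),\qquad\frac{\Delta^\top\Delta}{|G|}\preceq(1-c)\tau I.$$

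Hence the singular values of $\hat U_G$ are of order $\sqrt{|G|}$. The residual $E^0=(I-\Pi)U_G$ can also be written as $(I-\Pi)(\tau U_G-\Delta)/(1+\tau)$. Therefore, for a constant $c'>0$,

$$\frac{(E^0)^\top E^0}{|G|}\preceq\frac{\tau^2+(1-c)\tau+o(\tau)}{(1+\tau)^2}I\preceq(1-c')\frac\tau{1+\tau}I. \tag{17}$$

*Alignment.* The normalized matrix $W$ satisfies $\|W\|\le C\sqrt n$, $\|w_j\|^2\prec r$ and $\sigma_r(V_{\mathcal J}^\top W)\ge cn$. For $t=1$ this follows from Lemma 1, and for $t\ge2$ from (A1), (A2) and (8). Normalize the new stored matrix by the right factor $(V_{\mathcal J}^\top W)^{-1}$, which is the same for all blocks. Block $G$ becomes

$$X'_G=\Pi U_G+\Xi,\qquad\Xi=\Pi(\tilde M_G-M_G)W(V_{\mathcal J}^\top W)^{-1}.$$

Condition on $U$, $V$ and $\Omega_0,\dots,\Omega_{t-1}$. Then

$$\hat U_G^\top(\tilde M_G-M_G)W=\sum_{i\in G,\,j\in\mathcal J}\Big(\frac{\mathbf 1\{(i,j)\in\Omega_t\}}{q'}-1\Big)(M_{ij}-\hat M_{ij})\,\hat u_iw_j^\top$$

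is a sum of independent centered matrices. Since $1/q'\prec n/r$, (T2) applies with $v\prec\tau rn^2|G|$ and $L\prec n\sqrt{\tau r}$. Consequently, w.o.p.,

$$\|\Xi\|\prec\sqrt{\tau r}\prec\delta^5\sqrt{\tau|G|}.$$

The new error is $E'_G=U_G-X'_G=E^0-\Xi$. By (17), it satisfies the first part of (A1). The columns of $X'_G$ lie in the range of $\Pi$, so $(X'_G)^\top E'_G=-(X'_G)^\top\Xi$. This gives the second part.

Finally, $X'_G=\hat U_G\Theta$, where $\Theta=I+\hat U_G^+(\Xi-\Delta)$ satisfies $\|\Theta-I\|\le C\sqrt\tau$. Also $E'_G=U_G(I-\Theta)-\Delta\Theta$. Thus $(x'_i,e'_i/\sqrt\tau)=Ly_i$ for a single matrix $L$ of norm at most $C$, and (A2) and (A3) follow. ∎

## Appendix D: Proof of Lemma 4

We show that a random tangent vector can be estimated accurately from noisy entries. A nearly unobserved tangent direction would make this impossible. Efficiency is irrelevant here, so we delete single rows and columns instead of blocks.

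*A regression bound.* Let $V$ be a standard Gaussian $b\times r$ matrix with $n_2-\ell^2\le b\le n_2$, and let $S$ be a Bernoulli($q$) set of its rows. Put $R=(V_S^\top V_S+n^{-2}I)^{-1}$ and $h=r/(qb-r)$. We claim that w.o.p. in $V$,

$$\mathbb E_S\|RV_S^\top e_S\|^2\le(1+o(1))\,h\,\|e\|^2/b\quad\text{for all }e\in\mathbb R^b\text{ with }V^\top e=0. \tag{18}$$

For $j\notin S$, the variable $v_j^\top(V_S^\top V_S)^{-1}v_j$ is distributed as a ratio of independent chi-square variables with $r$ and $|S|-r+1$ degrees of freedom. Hence w.o.p. $h_j:=v_j^\top Rv_j=h+o(1)$ for all $j\notin S$. By Markov's inequality, w.o.p. $V$ is such that this also holds w.o.p. conditionally on $V$. Fix such a $V$, with $V^\top V=b(I+o(1))$.

Put $\beta=RV_S^\top e_S$ and $f=e-V\beta$. The normal equations give $\sum_{j\in S}f_jv_j^\top\beta=n^{-2}\|\beta\|^2\ge0$. As in (9) and (10), this implies

$$0\le\mathbb E_S\sum_{j\notin S}\Big[\frac{f_jv_j^\top\beta}{1+h_j}+\frac{h_jf_j^2}{(1+h_j)^2}\Big].$$

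Since $V^\top e=0$, we have

$$\sum_{j\notin S}f_jv_j^\top\beta\le-\|V\beta\|^2,\qquad\sum_{j\notin S}f_j^2\le\|e\|^2+\|V\beta\|^2 .$$

Let $P=\mathbb E_S\|V\beta\|^2$, and replace each $h_j$ by $h$. Exceptional sets $S$ are negligible because $\|\beta\|\le n\|e\|$. We get $0\le h\|e\|^2-P+o(\|e\|^2+P)$, which proves (18).

*An auxiliary estimation problem.* Consider the model in dimensions $a\times b$, with $0\le n_1-a\le\ell^2$ and $0\le n_2-b\le\ell^2$. Draw further independent standard Gaussian matrices $\dot U$ and $\dot V$, and put $Z=\dot UV^\top+U\dot V^\top$. An observer knows $U$, $V$ and $\Omega_0$, and sees the entries of $Z$ on $\Omega_0$ with independent $\mathcal N(0,n^{-2})$ noise.

Write $\dot U_\perp=(I-\Pi_U)\dot U$ and $\dot V_\perp=(I-\Pi_V)\dot V$. Let $a\,\phi(a,b)^2$ and $b\,\psi(a,b)^2$ be the minimum mean squared errors for $\dot U_\perp$ and $\dot V_\perp$, averaged over all the randomness. Both $\phi$ and $\psi$ are at most $\sqrt r$. We can write

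$$Z=FV^\top+U\dot V_\perp^\top,\qquad F=\dot U+U(V^+\dot V)^\top,\qquad(I-\Pi_U)F=\dot U_\perp.$$

To estimate row $F_i$, first take the conditional mean of $\dot V_\perp$ in the model with row $i$ deleted. Its error $E$ satisfies $V^\top E=0$, and $(E,V)$ is independent of $u_i$ and of the set $S$ observed in row $i$. Subtracting the resulting prediction from that row leaves $V_SF_i+E_Su_i$ plus noise. Multiplying by $RV_S^\top$ estimates $F_i$ with error

$$-n^{-2}RF_i+RV_S^\top E_Su_i+RV_S^\top(\text{noise}).$$

W.o.p. $\|R\|\le C/r$, and always $\|R\|\le n^2$. The other factors have polynomially bounded fourth moments, so exceptional events are negligible. Since $\mathbb E\|F_i\|^2\le2r$, the first and third terms have $L^2$ norm at most $C/n$. For the middle term, average over $u_i$ and apply (18) to each column of $E$. The number $h$ obeys the first bound in (4), so the root mean squared error per row of $F$, and hence $\phi(a,b)$, is at most

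$$\Big(\frac{n_1/n_2}{1+\epsilon/4}\Big)^{1/2}\psi(a-1,b)+\frac Cn .$$

By symmetry,

$$\psi(a,b)\le\Big(\frac{n_2/n_1}{1+\epsilon/4}\Big)^{1/2}\phi(a,b-1)+\frac Cn .$$

Alternating these inequalities $\lfloor\ell^2/2\rfloor$ times shows that $\psi(n_1,n_2)$ and $\psi(n_1-1,n_2)$ are at most $C/n$. In the full model, both $F$ and $\dot V_\perp$ can therefore be estimated with total mean squared error at most $C/n$.

*Conclusion.* Let $\mathcal A$ be the event that all singular values of $U$ and $V$ lie in $[c\sqrt n,2\sqrt n]$. It holds w.o.p. If $\Lambda$ is the posterior covariance of $Z$, the preceding bound gives $\mathbb E[\mathbf 1_{\mathcal A}\operatorname{tr}\Lambda]\le C$.

Given $U$ and $V$, the prior of $Z$ is Gaussian on $\mathcal T$, with covariance operator $\Lambda_0:Y\mapsto YVV^\top+UU^\top Y$. On $\mathcal A$, this operator is at least $cn$ on $\mathcal T$. With $\mathcal P_{\mathcal T}$ the projector onto $\mathcal T$,

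$$\Lambda^{-1}=\Lambda_0^{-1}+n^2\,\mathcal P_{\mathcal T}\mathcal P_{\Omega_0}\mathcal P_{\mathcal T}\quad\text{on }\mathcal T.$$

If $\mathcal A$ holds and $\lambda(\Omega_0)<n^{-3}$, then $\Lambda^{-1}$ has an eigenvalue at most $C/n$, and so $\operatorname{tr}\Lambda\ge cn$. By Markov's inequality, this has probability at most $C/n$. ∎

## References

[1] T. Vu and R. Raich, "On asymptotic linear convergence of projected gradient descent for constrained least squares," arXiv:2112.11760, 2021.

[2] P. Jain, R. Meka, and I. Dhillon, "Guaranteed rank minimization via singular value projection," *NeurIPS*, 2010.

[3] E. Candès and B. Recht, "Exact matrix completion via convex optimization," *Found. Comput. Math.*, 2009.

[4] R. Keshavan, A. Montanari, and S. Oh, "Matrix completion from a few entries," *IEEE Trans. Inf. Theory*, 2010.

[5] L. Ding and Y. Chen, "Leave-one-out approach for matrix completion: Primal and dual analysis," *IEEE Trans. Inf. Theory*, 2020.

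[6] E. Hariri, "Optimal matrix completion," arXiv:2611.40571, 2026.

[7] H. Yan et al., "Achieving order-optimal matrix completion via nuclear norm minimization," arXiv:2612.05894, 2026.

[8] J.-F. Cai, X. Lu, and J. You, "Near-optimal nonconvex matrix completion," arXiv:2609.17048, 2026.

[9] E. Candès and T. Tao, "The power of convex relaxation: Near-optimal matrix completion," *IEEE Trans. Inf. Theory*, 2010.

[10] J. Tanner and K. Wei, "Normalized iterative hard thresholding for matrix completion," *SIAM J. Sci. Comput.*, 2013.

[11] J. Bauch, B. Nadler, and P. Zilber, "Rank 2r iterative least squares: Efficient recovery of ill-conditioned low rank matrices from few entries," *SIAM J. Math. Data Sci.*, 2021.

[12] Y. Kabashima, F. Krzakala, M. Mézard, A. Sakata, and L. Zdeborová, "Phase transitions and sample complexity in Bayes-optimal matrix factorization," *IEEE Trans. Inf. Theory*, 2016.

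[13] E. Romanov and M. Gavish, "Near-optimal matrix recovery from random linear measurements," *PNAS*, 2018.

[14] A. Singer and M. Cucuringu, "Uniqueness of low-rank matrix completion by rigidity theory," *SIAM J. Matrix Anal. Appl.*, 2010.

[15] Y. Peled and N. Peleg, "On the rigidity of random graphs in high-dimensional spaces," preprint, 2024.

[16] P. Jain, P. Netrapalli, and S. Sanghavi, "Low-rank matrix completion using alternating minimization," *STOC*, 2013.

[17] D. Gamarnik and S. Misra, "A note on alternating minimization algorithm for the matrix completion problem," *IEEE Signal Process. Lett.*, 2016.

[18] N. Alon, R. Yuster, and U. Zwick, "Color-coding," *J. ACM*, 1995.

[19] S. Hopkins and D. Steurer, "Efficient Bayesian estimation from few samples: Community detection and related problems," *FOCS*, 2017.

[20] N. El Karoui, D. Bean, P. Bickel, C. Lim, and B. Yu, "On robust regression with high-dimensional predictors," *PNAS*, 2013.

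[21] R. Vershynin, "Introduction to the non-asymptotic analysis of random matrices," in *Compressed Sensing*, Cambridge Univ. Press, 2012.

[22] J. Tropp, "User-friendly tail bounds for sums of random matrices," *Found. Comput. Math.*, 2012.

[23] R. Latała, R. van Handel, and P. Youssef, "The dimension-free structure of nonhomogeneous random matrices," *Invent. Math.*, 2018.
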